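\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Rp}{\mathbb R^N_+}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[One-dimensional symmetry in half-spaces]{One-dimensional symmetry in half-spaces of positive solutions to $-\Delta_p u=f(u)$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive solutions of $-\Delta_pu=f(u)$ in a half-space that vanish on the boundary. For $p>2$, Farina, Montoro and Sciunzi proved that solutions with bounded gradient increase in the normal direction, if $f$ is positive and $f(t)/t^{p-1}$ has a finite limit at zero. Under weaker assumptions, for all $p>1$ and in every dimension, we prove that the solutions depend on the normal variable alone, and we classify them. We also show that, for any nonnegative locally Lipschitz $f$, monotone solutions are one-dimensional, whatever their growth. This yields the Liouville theorem for $-\Delta_pu=u^q$ for all exponents, among solutions that are monotone or bounded on strips. For $p=2$ it proves the half-space conjecture of Berestycki, Caffarelli and Nirenberg for nonnegative nonlinearities.
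\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the classification of the solutions of
\begin{equation}\label{P}
\begin{cases}
-\Delta_p u=f(u) & \text{in }\Rp,\\
u>0 & \text{in }\Rp,\\
u=0 & \text{on }\partial\Rp,
\end{cases}
\end{equation}
where $N\ge2$, $1<p<\infty$ and $\Rp=\{(x',y)\in\R^{N-1}\times\R:\ y>0\}$. Two conditions on $f$ will be used:

\medskip
\begin{itemize}
\item[$(h_1)$] $f:[0,\infty)\to[0,\infty)$ is continuous, and locally Lipschitz continuous in $(0,\infty)$;
\smallskip
\item[$(h_2)$] either $\displaystyle\lim_{t\to0^+}\frac{f(t)}{t^{p-1}}=0$ or $\displaystyle\liminf_{t\to0^+}\frac{f(t)}{t^{p-1}}\in(0,\infty]$.
\end{itemize}
\medskip

\noindent By a solution we mean a weak solution of class $C^1(\overline{\Rp})$, with no bound at infinity. We call $u$ \emph{monotone} if $u_y:=\partial u/\partial y\ge0$ in $\Rp$, and \emph{bounded on strips} if it is bounded in $\Sigma_\lambda:=\R^{N-1}\times(0,\lambda)$ for every $\lambda>0$. We set $F(t)=\int_0^tf$.

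\medskip
\noindent For $p=2$, with $f$ locally Lipschitz in $[0,\infty)$ and $f(0)\ge0$, the moving plane method shows that solutions bounded on strips are monotone \cite{BCN2,Fa}. Berestycki, Caffarelli and Nirenberg \cite{BCN1,BCN2} proved that a bounded solution is a function of $y$ if $f(\sup u)\le0$, and conjectured that every bounded solution has $f(\sup u)=0$ and is therefore one-dimensional. For $f\ge0$ this was obtained for $N\le5$ by Farina and Valdinoci \cite{FV} and for $N\le11$ by Dupaigne and Farina \cite{DF}. Beuvin and Farina treated unbounded monotone solutions for $N\le10$, under growth conditions on $f$ (see the account in \cite[Remark 1.3]{LS}). In arbitrary dimension, nonexistence is known for nontrivial convex $f\ge0$ with $f(0)=0$, by Chen, Lin and Zou \cite{CLZ} for bounded solutions and by Dupaigne, Sirakov and Souplet \cite{DSS} for monotone ones. Very recently Li and Souplet \cite{LS} replaced convexity by the condition that $f(t)/t$ be nondecreasing.

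\medskip
\noindent Much less is known for $p\ne2$. For positive $f$, the monotonicity of solutions with bounded gradient was proved in \cite{FMS1,FMRS} when $p<2$ (see \cite{EFMS,Le2} for sign-changing $f$). The case $p>2$, after \cite{FMS2}, is the subject of the paper \cite{FMS3} by Farina, Montoro and Sciunzi, which is our starting point. Its main theorem gives $u_y>0$ when $|\nabla u|\in L^\infty(\Rp)$, $f$ is locally Lipschitz in $[0,\infty)$ and positive in $(0,\infty)$, and $f(t)/t^{p-1}$ has a finite limit at zero. One-dimensional symmetry has been proved for bounded solutions if $N\le3$, with restrictions on $p$ \cite{DS2,FMS1,FMS2}, and in higher dimensions under assumptions that force $f(\sup u)=0$ \cite{DG,Le1}. For $f(t)=t^q$, nonexistence is proved in \cite{FMS3} for $q$ below an exponent $q_c(N,p)$ of Joseph--Lundgren type, and below $q_c(N-1,p)$ if $u$ is bounded. Galakhov and Salieva \cite{GS} recently reached $q_c(N-1,p)$ for all solutions with bounded gradient, and left the larger exponents open.

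\medskip
\noindent Our main result weakens the hypotheses of \cite[Theorem 1.1]{FMS3} and replaces its conclusion by a complete classification.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $N\ge2$. Assume $(h_1)$, $(h_2)$ and, if $p>2$, that $f>0$ in $(0,\infty)$. Then every solution of \eqref{P} which is bounded on strips satisfies
\[
u(x',y)=u(y)\qquad\text{and}\qquad u'(y)>0\quad\text{for all }y\ge0 .
\]
When $f>0$ in $(0,\infty)$, such solutions exist if and only if $\int_0^\infty f<\infty$, and they are exactly the functions defined by
\begin{equation}\label{profile}
\int_0^{u(y)}\frac{dt}{(M-F(t))^{1/p}}=\Big(\frac p{p-1}\Big)^{1/p}y,
\end{equation}
with a constant $M\ge\int_0^\infty f$.
\end{theorem}

The positivity of $f$, condition $(h_2)$ and the bound on strips are needed only to prove monotonicity. Indeed we have the following

\begin{theorem}\label{mono}
Let $1<p<\infty$ and $N\ge2$, and assume $(h_1)$. Then every monotone solution of \eqref{P} depends only on $y$.
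\end{theorem}

No growth condition is placed on $u$ or on $f$. As far as we know the statement is new also for $p=2$, where it contains the results on monotone solutions with $f\ge0$ recalled above. The sign of $f$ matters: the monotone function $ye^{x_1}$ solves \eqref{P} with $p=2$ and $f(t)=-t$.

\begin{corollary}\label{bcn}
Let $1<p\le2$ and let $f\ge0$ be locally Lipschitz in $[0,\infty)$. Then every solution of \eqref{P} which is bounded on strips depends only on $y$, and $f(\sup u)=0$ if $u$ is bounded. In particular, the conjecture of Berestycki, Caffarelli and Nirenberg holds in all dimensions when $f\ge0$.
\end{corollary}

We also classify the solutions considered in \cite[Theorem 1.2]{FMS3}.

\begin{theorem}\label{ac}
Let $1<p<\infty$. Let $f$ be continuous in $[0,\infty)$, locally Lipschitz in $(0,\infty)$, and satisfy $(h_2)$. Suppose that, for some $t_0>0$ and $C>0$,
\[
0<f(t)\le C(t_0-t)^{p-1}\quad\text{in }(0,t_0),\qquad f(t)<0\quad\text{in }(t_0,\infty).
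\]
Then every bounded solution of \eqref{P} is given by \eqref{profile} with $M=F(t_0)$.
\end{theorem}

This was known under a lower bound $f(t)\ge ct^\gamma$ near zero, with $\gamma=p-1$ in \cite{DG} and with $\gamma=\frac{(p-1)(N-1)}{N-p-1}$ (if $N>p+1$) in \cite{Le1}. Here $f$ may vanish at zero to any order. Finally, the restrictions on $q$ in \cite[Theorem 1.3]{FMS3} and in \cite{GS} can be dropped.

\begin{theorem}\label{liouville}
Let $1<p<\infty$ and $N\ge2$. Assume $(h_1)$, $f>0$ in $(0,\infty)$ and $\int_0^\infty f=\infty$. Then \eqref{P} has no monotone solution. If also $(h_2)$ holds, it has no solution bounded on strips. Both statements apply to $f(t)=t^q$ for every $q>0$.
\end{theorem}

We make no claim about solutions that are neither monotone nor bounded on strips.

\medskip
\noindent The main idea is to work with $v=u_y/|\nabla u|$, the vertical component of the unit normal to the level sets. It equals $1$ on the boundary, and where it is nonnegative it is a supersolution of a linear equation with weight $|\nabla u|^p$. When the same operator acts on a decreasing function of $y$, the term containing $f$ has a good sign, and the term containing the curvature of the level sets carries a factor $v$ which allows it to be absorbed. As a result, monotonicity in $\Sigma_L$ improves to
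\[
u_y\ge\Theta(y/L)\,|\nabla u|\quad\text{in }\Sigma_L,
\]
where $\Theta$ depends only on $N$ and $p$, and $\Theta(0)=1$. Symmetry follows as $L\to\infty$.

Several ingredients come from earlier work. The equation for $v$ is derived from the divergence identity for quotients of derivatives used in \cite{BCN2}, and it encodes the geometric inequality of Sternberg and Zumbrun \cite{SZ} (see \cite{FSV} for $p\neq2$). Comparing $v$ with a barrier is in the spirit of Korevaar's gradient estimate \cite{Ko}, and we do it through an integral maximum principle of the kind found in \cite{PRS,DSS}. To control the weight for unbounded solutions we adapt an idea of Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} (see also \cite{CMS}). Our moving plane argument follows the scheme of \cite{FMS1,FMS3}, with the above estimate replacing the weighted strong comparison principles.

\medskip
\noindent Section \ref{pre} lists the known results that we use. Section \ref{sym} contains the estimate for $v$ and the proof of Theorem \ref{mono}. In Section \ref{mov} we prove Theorem \ref{main} and then the remaining statements.

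\section{Preliminaries}\label{pre}

The letters $c,C$ stand for positive constants whose values may change. We write $t^+=\max\{t,0\}$ and $e_N=(0,1)$. The balls of radius $R$ centered at the origin of $\R^N$ and $\R^{N-1}$ are $B_R$ and $B_R'$, and $B_R^+=B_R\cap\Rp$. The reflection of $u$ is
\[
u_\lambda(x',y)=u(x',2\lambda-y).
\]

\begin{theorem}[Regularity, \cite{Di,To,CM}]\label{reg}
Let $W$ be a weak solution of $-\Delta_pW=h$ in $B_2$ with $|W|,|h|\le K$. Then $\|W\|_{C^{1,\alpha}(B_1)}\le C$, where $\alpha\in(0,1)$ and $C$ depend only on $N,p,K$. Moreover $|\nabla W|^{p-2}\nabla W\in W^{1,2}_{loc}(B_2;\R^N)$.
\end{theorem}

By odd reflection, the $C^{1,\alpha}$ bound holds up to a flat boundary on which $W=0$. Hence, if a solution $u$ of \eqref{P} is bounded on strips, so is $\nabla u$, and every sequence of horizontal translates of $u$ has a subsequence converging in $C^1_{loc}(\overline{\Rp})$ to a nonnegative solution of the equation.

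Under $(h_1)$, a positive solution is of class $C^2$ where its gradient is not zero, by Schauder theory. If two positive solutions have the same nonzero gradient at a point, then near that point their difference solves a linear uniformly elliptic equation in nondivergence form with bounded coefficients. The classical strong maximum principle and Hopf lemma \cite[Chapter 3]{GT} then apply to it.

\begin{theorem}[Strong maximum principle and Hopf lemma, \cite{V}]\label{smp}
Let $W\in C^1(D)$ be nonnegative and satisfy $-\Delta_pW+KW^{p-1}\ge0$ in a domain $D$, with $K\ge0$ and $\Delta_pW\in L^\infty_{loc}(D)$. Then $W\equiv0$ or $W>0$ in $D$. In the second case, the inner normal derivative is positive at each boundary point where $W$ vanishes, is of class $C^1$, and an interior sphere exists.
\end{theorem}

In particular, under $(h_1)$ every solution of \eqref{P} satisfies
\begin{equation}\label{hopf}
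u_y=|\nabla u|>0\quad\text{on }\partial\Rp .
\end{equation}

\begin{theorem}[Harnack type inequalities, \cite{Tr,PS}]\label{har}
Let $W\ge0$ be locally Lipschitz.
\begin{itemize}
\item[(a)] There is $s_0=s_0(N,p)>0$ with the following property. If $-\Delta_pW\ge0$ in $\Rp$, $D\Subset\Rp$ is open and $0<s\le s_0$, then $|D|^{-1}\int_DW^s\le C\inf_DW^s$. The constant $C=C(N,p,s,D)$ does not change when $D$ is replaced by $RD$, $R>0$.
\item[(b)] If $|\Delta_pW|\le W^{p-1}$ in $B_{4r}$ and $r\le1$, then $\sup_{B_r}W\le C(N,p)\inf_{B_r}W$.
\item[(c)] If $-\Delta_pW\le W^{p-1}$ in $B_{2R}$ and $s>0$, then $\sup_{B_R}W^s\le C(N,p,s,R)\int_{B_{2R}}W^s$.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{KSZ}}]\label{ksz}
A nonnegative $p$-harmonic function in $\Rp$ which vanishes continuously on $\partial\Rp$ is a multiple of $y$.
\end{theorem}

We shall also need the usual logarithmic estimate. Let $u$ solve \eqref{P} with $f\geq0$, and let $\phi\ge0$ be Lipschitz with compact support in $\Rp$. Testing the equation with $\phi^pu^{1-p}$ and using Young's inequality, one gets
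\begin{equation}\label{log}
\int\Big(\frac{f(u)}{u^{p-1}}+\frac{|\nabla u|^p}{u^p}\Big)\phi^p\,dx\le C(p)\int|\nabla\phi|^p\,dx .
\end{equation}
Lastly, for $\xi,\xi'\in\R^N$ not both zero, we have, with constants depending on $p$,
\begin{equation}\label{vec}
\begin{aligned}
(|\xi|^{p-2}\xi-|\xi'|^{p-2}\xi')\cdot(\xi-\xi')&\ge c\,(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
\big||\xi|^{p-2}\xi-|\xi'|^{p-2}\xi'\big|&\le C(|\xi|+|\xi'|)^{p-2}|\xi-\xi'| .
\end{aligned}
\end{equation}

\section{Proof of Theorem \ref{mono}}\label{sym}

Throughout this section $f$ satisfies $(h_1)$ and $u$ solves \eqref{P}. Let $g=|\nabla u|$ and $\Omega=\{x\in\Rp:g(x)>0\}$, so that $u\in C^2(\Omega)$. In $\Omega$ we define
\[
\nu=\frac{\nabla u}{g},\qquad v=\nu\cdot e_N,\qquad H=\dv\nu,\qquad b=\frac{f(u)}{g^{p-1}}\ge0,
\]
\[
A=I+(p-2)\,\nu\otimes\nu,\qquad Q=\sum_{j=1}^NA\nabla\nu_j\cdot\nabla\nu_j,\qquad d\mu=g^p\,dx,
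\]
and we write $\partial_\nu=\nu\cdot\nabla$. Integrals with respect to $\mu$ are taken over $\Omega$, and sets such as $\{v<\beta\}$ are subsets of $\Omega$. The eigenvalues of $A$ lie between
\[
a:=\min\{1,p-1\}\qquad\text{and}\qquad p .
\]
Complete $\nu$ at a given point to an orthonormal basis $\tau_1,\dots,\tau_{N-1},\nu$. Since $|\nu|=1$, we have $H=\sum_k\tau_k\cdot\partial_{\tau_k}\nu$, while $Q=\sum_k|\partial_{\tau_k}\nu|^2+(p-1)|\partial_\nu\nu|^2$. Therefore
\begin{equation}\label{HQ}
H^2\le(N-1)Q,\qquad (p-1)|\partial_\nu\nu|^2\le Q .
\end{equation}
Differentiating the equation, we find for $i=1,\dots,N$
\begin{equation}\label{lin}
\int g^{p-2}A\nabla\partial_iu\cdot\nabla\psi\,dx=\int f'(u)\,\partial_iu\,\psi\,dx
\end{equation}
for all Lipschitz $\psi$ with compact support in $\Omega$. Here $f'(u)$ is defined a.e.\ in $\Omega$, and it is bounded in $K\cap\Omega$ for each compact $K\subset\Rp$.

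As in \cite{DS1}, choose $\psi=\operatorname{sign}(\partial_iu)(|\partial_iu|-\eps)^+\eta^2$ with $\eta\in C^\infty_c(\Rp)$. Young's inequality gives
\[
\int_{\{|\partial_iu|>\eps\}}g^{p-2}|\nabla\partial_iu|^2\eta^2\,dx\le C\int_\Omega\big(g^p|\nabla\eta|^2+|f'(u)|g^2\eta^2\big)dx ,
\]
and letting $\eps\to0$ we obtain
\begin{equation}\label{hess}
\int_{K\cap\Omega}g^{p-2}|D^2u|^2\,dx<\infty\qquad\text{for every compact }K\subset\Rp .
\end{equation}
Since $|D\nu|\le|D^2u|/g$, the functions $Q$, $H^2$ and $|\nabla v|^2$ are $\mu$-integrable on such sets $K\cap\Omega$. So is $b$, because $b\,d\mu=f(u)g\,dx$.

We call $\varphi:\Omega\to\R$ \emph{admissible} if it is bounded and locally Lipschitz, vanishes outside a compact subset of $\Rp$, and has $|\nabla\varphi|\in L^2(\mu)$. By \eqref{hopf}, bounded subsets of $\{v<\beta\}$ stay away from $\partial\Rp$ when $\beta<1$. Hence a Lipschitz function of $(x,v)$ is admissible if it vanishes for large $|x|$ and for $v\ge\beta$, with some $\beta<1$.

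\begin{lemma}\label{ident}
In $\Omega$ we have
\begin{equation}\label{gradg}
\frac{\nabla g}{g}=\partial_\nu\nu-\frac{H+b}{p-1}\,\nu .
\end{equation}
Moreover, for every admissible $\varphi$,
\begin{align}
\int A\nabla v\cdot\nabla\varphi\,d\mu&=\int Q\,v\,\varphi\,d\mu,\label{Iv}\\
\int Ae_N\cdot\nabla\varphi\,d\mu&=\int\big[(pb+2H)v-2(p-1)\partial_\nu v\big]\varphi\,d\mu,\label{Iy}\\
(p-1)\int\partial_\nu\varphi\,d\mu&=\int(pb+H)\varphi\,d\mu.\label{In}
\end{align}
\end{lemma}

\begin{proof}
By the symmetry of the Hessian, $\nabla g=D^2u\,\nu=\partial_\nu(g\nu)=(\partial_\nu g)\nu+g\,\partial_\nu\nu$. The equation $-\dv(g^{p-1}\nu)=f(u)$ reads $(p-1)\partial_\nu g=-(H+b)g$. This proves \eqref{gradg}, from which
\[
\dv(g^p\nu)=-\frac{g^p}{p-1}(pb+H),\qquad
\dv(g^pe_N)=p\,g^p\Big(\partial_\nu v-\frac{H+b}{p-1}\,v\Big).
\]
As $Ae_N=e_N+(p-2)v\nu$, these two formulas give
\begin{align*}
g^{-p}\dv(g^pAe_N)&=p\Big(\partial_\nu v-\frac{H+b}{p-1}\,v\Big)+(p-2)\Big(\partial_\nu v-\frac{pb+H}{p-1}\,v\Big)\\
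&=2(p-1)\partial_\nu v-(pb+2H)v .
\end{align*}
Suppose first that $\varphi$ has compact support in $\Omega$. Then \eqref{Iy} and \eqref{In} follow by integration by parts. To get \eqref{Iv}, use \eqref{lin} with $i=N$ and test function $\psi\,\partial_ju$, then with $i=j$ and test function $\psi\,\partial_Nu$, and subtract. The terms with $f'$ cancel. Since $A$ is symmetric and $\partial_ju\,\nabla\partial_Nu-\partial_Nu\,\nabla\partial_ju=g^2(\nu_j\nabla v-v\nabla\nu_j)$, what remains is
\[
\int A(\nu_j\nabla v-v\nabla\nu_j)\cdot\nabla\psi\,d\mu=0 .
\]
Take $\psi=\nu_j\varphi$ and sum over $j$. Using $\sum_j\nu_j^2=1$ and $\sum_j\nu_j\nabla\nu_j=0$, we obtain \eqref{Iv}.

Now let $\varphi$ be admissible and vanish outside the compact set $K\subset\Rp$. Put $\chi_\eps=\min\{1,(g/\eps-1)^+\}$. The function $\chi_\eps\varphi$ has compact support in $\Omega$, and by \eqref{hess}
\[
\int_K|\nabla\chi_\eps|^2d\mu\le4\int_{K\cap\{\eps<g<2\eps\}}g^{p-2}|D^2u|^2dx\longrightarrow0\qquad\text{as }\eps\to0 .
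\]
Thus $\nabla(\chi_\eps\varphi)\to\nabla\varphi$ in $L^2(\mu)$ and $\chi_\eps\varphi\to\varphi$ boundedly in $\Omega$. The three identities pass to the limit.
\end{proof}

The next result is the core of the paper. Define
\[
\Theta(t)=1-\frac aN\log\big(1+(e^{N/a}-1)t\big),\qquad 0\le t\le1 .
\]
Then $\Theta(0)=1$, $\Theta(1)=0$, $\Theta'<0$ and $a\Theta''=N(\Theta')^2$.

\begin{proposition}\label{cone}
Let $L>0$. Assume that $u_y\ge0$ in $\Sigma_L$ and that
\begin{equation}\label{growth}
\int_{\Sigma_L\cap\{v<1-\delta\}}e^{-|x'|}\,d\mu<\infty\qquad\text{for every }\delta\in(0,1).
\end{equation}
Then
\[
u_y\ge\Theta(y/L)\,|\nabla u|\quad\text{in }\Sigma_L .
\]
Condition \eqref{growth} holds in particular if $u$ is bounded on strips.
\end{proposition}

\begin{proof}
The last assertion is clear, since $g$ is then bounded in $\Sigma_L$.

Let $\theta(y)=\Theta(y/L)$, $c_0=\min_{[0,L]}|\theta'|>0$ and $w=\theta(y)-v$. Let $\varphi\ge0$ be admissible and vanish outside a compact subset of $\Sigma_L$. We have
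\[
A\nabla\theta\cdot\nabla\varphi=Ae_N\cdot\nabla(\theta'\varphi)-(Ae_N\cdot e_N)\,\theta''\varphi .
\]
We apply \eqref{Iy} to $\theta'\varphi$, subtract \eqref{Iv}, and substitute $\partial_\nu v=\theta'v-\partial_\nu w$. This gives
\begin{align*}
\int A\nabla w\cdot\nabla\varphi\,d\mu=\int\Big[&\,p\,b\,v\,\theta'-2(p-1)v(\theta')^2+v\,(2H\theta'-Q)\\
&-(Ae_N\cdot e_N)\,\theta''+2(p-1)\theta'\partial_\nu w\Big]\varphi\,d\mu .
\end{align*}
Recall that $0\le v\le1$ in $\Sigma_L\cap\Omega$. The first two terms in the bracket are nonpositive, because $b\ge0$ and $\theta'<0$. By \eqref{HQ}, the third is at most $(N-1)(\theta')^2$. The fourth is at most $-a\theta''=-N(\theta')^2$. So the bracket does not exceed
\[
-(\theta')^2+2p|\theta'||\nabla w|\le-\tfrac12(\theta')^2+2p^2|\nabla w|^2,
\]
and therefore
\begin{equation}\label{sub}
\int A\nabla w\cdot\nabla\varphi\,d\mu+\frac{c_0^2}2\int\varphi\,d\mu\le2p^2\int|\nabla w|^2\varphi\,d\mu .
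\end{equation}

Fix $\delta\in(0,1)$. Let $z=(w-\delta)^+$ in $\Sigma_L\cap\Omega$ and $z=0$ in the rest of $\Omega$. Then $0\le z\le1$, and where $z>0$ we have both $v<1-\delta$ and $\theta(y)>\delta$. Hence we may take $\varphi=z^k\eta^2$ in \eqref{sub}, with $k\ge2$ and $\eta=\eta(x')\ge0$ Lipschitz with compact support in $\R^{N-1}$. We get
\begin{align*}
ka\int z^{k-1}|\nabla z|^2\eta^2d\mu&+\frac{c_0^2}2\int z^k\eta^2d\mu
\le\int z^k\big(2p^2|\nabla z|^2\eta^2+2p|\nabla z|\,\eta\,|\nabla\eta|\big)d\mu\\
&\le2p^2(1+c_0^{-2})\int z^k|\nabla z|^2\eta^2d\mu+\frac{c_0^2}2\int z^k|\nabla\eta|^2d\mu .
\end{align*}
Choose $k$ with $ka\ge2p^2(1+c_0^{-2})$. Since $z^k\le z^{k-1}$, we are left with
\[
\int z^k\eta^2\,d\mu\le\int z^k|\nabla\eta|^2\,d\mu .
\]
Taking $\eta=(e^{-|x'|/2}-\eps)^+$ and letting $\eps\to0$, we find
\[
\int z^ke^{-|x'|}\,d\mu\le\frac14\int z^ke^{-|x'|}\,d\mu .
\]
This integral is finite by \eqref{growth}, so $z\equiv0$. As $\delta$ is arbitrary, $v\ge\theta$ in $\Sigma_L\cap\Omega$. Outside $\Omega$ the claimed inequality is trivial.
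\end{proof}

For solutions bounded on strips, Proposition \ref{cone} is all we need from this section. We now show that \eqref{growth} is automatic for monotone solutions.

\begin{proposition}\label{energy}
Let $u$ be monotone and let $\delta\in(0,1)$. Then there are $C,\kappa>0$ such that
\[
\mu\big(B_R\cap\{v<1-\delta\}\big)\le CR^\kappa\qquad\text{for all }R\ge1 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: $v>0$ in $\Omega$.} By \eqref{lin} and the linear Harnack inequality \cite[Theorem 8.20]{GT}, in each component of $\Omega$ the function $u_y$ is positive or identically zero. Suppose it vanishes in a component. There $\partial_y\nabla u=0$, so $\nabla u$ is a nonzero constant along each vertical segment contained in the component. By continuity, such a segment extends down to $\partial\Rp$ within the component. This contradicts \eqref{hopf}.

\smallskip
\emph{Step 2: a curvature bound.} Let $\beta=1-\delta/2$ and $z=(\beta-v)^+$. Let $\eta\ge0$ be Lipschitz with compact support in $\R^N$; it need not vanish on $\partial\Rp$. For $\eps>0$ the function $z\eta^2/(v+\eps)$ is admissible, and \eqref{Iv} becomes
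\[
\int\frac{v}{v+\eps}\,Qz\eta^2d\mu+(\beta+\eps)\int\frac{A\nabla z\cdot\nabla z}{(v+\eps)^2}\,\eta^2d\mu=-2\int\frac{z\eta}{v+\eps}\,A\nabla z\cdot\nabla\eta\,d\mu .
\]
We apply Young's inequality on the right and let $\eps\to0$. Since $0<v\le1$ and $z^2\le z$, we obtain
\begin{equation}\label{curv}
\int\big(Qz^2+|\nabla z|^2\big)\eta^2\,d\mu\le C\int z^2|\nabla\eta|^2\,d\mu .
\end{equation}

\smallskip
\emph{Step 3: a reverse H\"older inequality.} Define $G=g^pz^2$ in $\Omega$ and $G=0$ in $\R^N\setminus\Omega$. By \eqref{hopf}, $G$ is continuous in $\R^N$. Identity \eqref{In} with $\varphi=z^2\eta^2$, together with \eqref{HQ} and \eqref{curv}, gives
\[
\int b\,z^2\eta^2d\mu\le C\int\big(|H|z^2\eta^2+z|\nabla z|\eta^2+z^2\eta|\nabla\eta|\big)d\mu\le C\int G\,(\eta^2+|\nabla\eta|^2)\,dx .
\]
By \eqref{gradg}, \eqref{HQ} and $b\ge0$ we have $|\nabla g|\le Cg\,(Q^{1/2}+b)$. Using \eqref{curv} once more, we deduce
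\[
\int_\Omega|\nabla(G\eta^2)|\,dx\le C\int G\,(\eta^2+|\nabla\eta|^2)\,dx .
\]
The functions $(G\eta^2-\eps)^+$ are Lipschitz with compact support in $\Omega$. Applying the Sobolev inequality to them and letting $\eps\to0$, we get
\[
\|G\eta^2\|_{L^{N/(N-1)}(\R^N)}\le C\int G\,(\eta^2+|\nabla\eta|^2)\,dx .
\]
For $R\ge1$ let $\zeta_R=\min\{1,(2-|x|/R)^+\}$. Take $\eta=\zeta_R^m$, with $m\ge2$ to be fixed, and call $X$ the left-hand side. With $\gamma=N/(m+N-1)$, H\"older's inequality yields
\[
X\le C\int(G\zeta_R^{2m})^{1-\frac1m}\,G^{\frac1m}\,dx\le CX^{1-\frac1m}\Big(\int_{B_{2R}}G^\gamma dx\Big)^{\frac1{m\gamma}} .
\]
Now $X<\infty$, $G\le g^p$, and $z\ge\delta/2$ in $\{v<1-\delta\}$. Consequently
\begin{equation}\label{rh}
\frac{\delta^2}4\,\mu\big(B_R\cap\{v<1-\delta\}\big)\le\int_{B_R}G\,dx\le CRX\le CR\Big(\int_{B_{2R}^+}g^{p\gamma}dx\Big)^{1/\gamma},
\end{equation}
with $C=C(N,p,m)$.

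\smallskip
\emph{Step 4: small powers of $g$.} Fix $m$ so large that $s:=p\gamma/(1-\gamma)\le\min\{s_0,1/2\}$. By Young's inequality,
\begin{equation}\label{split}
g^{p\gamma}\le\Big(\frac{y\,g}u\Big)^p+\Big(\frac uy\Big)^s .
\end{equation}
We use \eqref{log} with $\phi=(y-\eps)^+\zeta_{2R}$, which has $|\nabla\phi|\le3$, and let $\eps\to0$. It shows that the first term on the right of \eqref{split} has integral at most $CR^N$ over $B_{2R}^+$.

For the second term, let $D_R=B'_R\times(R,3R)$ and let $J(R)$ be the mean of $u^s$ over $D_R$. Half of $D_R$ lies in $D_{2R}$, so Theorem \ref{har}(a) gives
\[
J(2R)\le C\inf_{D_{2R}}u^s\le2C\,J(R),
\]
with $C$ independent of $R$. Thus $J$ grows at most polynomially. Since $u$ is monotone and $s<1$,
\[
\int_{B_{2R}^+}\Big(\frac uy\Big)^sdx\le\int_0^{2R}\frac{dy}{y^s}\int_{B'_{2R}}u(x',2R)^s\,dx'\le CR^{N-s}J(2R).
\]
Hence the right-hand side of \eqref{rh} grows at most polynomially.
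\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
By Proposition \ref{energy}, condition \eqref{growth} holds for every $L$. Fix $(x',y)\in\Rp$. Proposition \ref{cone} gives $u_y\ge\Theta(y/L)|\nabla u|$ at this point for all $L>y$. Letting $L\to\infty$ we obtain $u_y\ge|\nabla u|$, that is, $\nabla_{x'}u=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mov}

It remains to establish monotonicity. In the next three statements we assume that $(h_1)$ and $(h_2)$ hold, that $u$ is a solution of \eqref{P} bounded on strips, and that
\begin{equation}\label{pos}
\text{either }\ p\le2,\quad\text{or }\ f>0\ \text{ in }\big(0,\sup\nolimits_{\Sigma_\lambda}u\big]\ \text{ for every }\lambda>0 .
\end{equation}
These assumptions pass to every positive limit of horizontal translates of $u$. We first use Proposition \ref{cone} to exclude critical points.

\begin{lemma}\label{strict}
If $u_y\ge0$ in $\Sigma_\lambda$, then $u_y>0$ in $\Sigma_\lambda$. If in addition $u\le u_\lambda$ in $\Sigma_\lambda$, then $u<u_\lambda$ for $0\le y<\lambda$.
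\end{lemma}

\begin{proof}
We keep the notation of Section \ref{sym} and set $V=g^{p-2}\nabla u$ and $\phi=u_y^{p-1}$. Fix a ball $B\Subset\Sigma_\lambda$. By Theorem \ref{reg}, $V\in W^{1,2}(B)$. By Proposition \ref{cone}, $v\ge c>0$ in $B\cap\Omega$, so $V$ maps $B$ into the convex cone $\{\xi_N\ge c|\xi|\}$. On this cone the function $\xi\mapsto\xi_N^{p-1}|\xi|^{2-p}$, which is homogeneous of degree one, is Lipschitz. Its composition with $V$ is $\phi$, and hence $\phi\in W^{1,2}(B)$.

Put $\tilde A=(p-1)^{-1}v^{2-p}A$ and $Y=v^{1-p}\nu$ in $B\cap\Omega$, and $\tilde A=I$ and $Y=0$ in $B\setminus\Omega$. Then $\tilde A$ and $Y$ are bounded, $\tilde A$ is uniformly elliptic, and
\[
V=\phi\,Y,\qquad \partial_yV=\tilde A\nabla\phi\qquad\text{a.e.\ in }B .
\]
In $\Omega$ the second identity follows from $\partial_yV=g^{p-2}A\nabla u_y$. Outside $\Omega$ both $V$ and $\phi$ vanish, and so do their derivatives a.e.

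Next, there is $K>0$ such that
\[
|\partial_y(f(u))|\le Cu_y\le K\,(f(u)+\phi)\qquad\text{a.e.\ in }B .
\]
Indeed $u_y\le C\phi$ if $p\le2$, while $\inf_Bf(u)>0$ if $p>2$. We differentiate the equation $-\dv V=f(u)$ in $y$, and then use the same equation to rewrite $f(u)$. For $0\le\psi\in C_c^\infty(B)$ this gives
\[
\int\tilde A\nabla\phi\cdot\nabla\psi\ge-K\int(f(u)+\phi)\psi=-K\int\big(\phi\,Y\cdot\nabla\psi+\phi\,\psi\big).
\]
So $\phi$ is a nonnegative supersolution of a linear uniformly elliptic equation with bounded coefficients. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, its zero set is open. This set is also closed in $\Sigma_\lambda$, and by \eqref{hopf} it is not all of $\Sigma_\lambda$. Hence it is empty.

Now let $u\le u_\lambda$ in $\Sigma_\lambda$. At a point of $\Sigma_\lambda$ where $u=u_\lambda$ the two gradients agree, and they are not zero. By the classical strong maximum principle, the set of such points is open and closed in $\Sigma_\lambda$. It is empty because $u=0<u_\lambda$ on $\partial\Rp$.
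\end{proof}

The second lemma describes $u$ in the regions where it is small. The normalization is taken from \cite[Section 3]{FMS3}.

\begin{lemma}\label{small}
Suppose that $\alpha_n:=u(x_n',1)\to0$. Then, along a subsequence,
\[
W_n(x',y):=\alpha_n^{-1}u(x'+x_n',y)\longrightarrow y\qquad\text{in }C^1_{loc}(\overline{\Rp}).
\]
\end{lemma}

\begin{proof}
Along a subsequence, the translates $\alpha_nW_n$ converge in $C^1_{loc}(\overline{\Rp})$ to a nonnegative solution of the equation which vanishes at $e_N$. By Theorem \ref{smp} the limit is zero. If $f(t)\ge ct^{p-1}$ near zero, then \eqref{log}, applied to the translates, gives $c\int\phi^p\le C\int|\nabla\phi|^p$ for all $0\le\phi\in C_c^\infty(\Rp)$. Dilating $\phi$ shows that this is false. So the first alternative in $(h_2)$ holds, and
\[
-\Delta_pW_n=c_n(x)W_n^{p-1},\qquad W_n(e_N)=1,
\]
where $0\le c_n\to0$ uniformly on bounded subsets of $\Rp$.

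Fix $R\ge1$, and let $n$ be so large that $c_n\le1$ in $B_{4R}^+$. A point of $B_{2R}^+$ at height $y$ is joined to $e_N$ by a chain of at most $C(1+|\log y|)$ balls to which Theorem \ref{har}(b) applies. Hence $W_n\le Cy^{-K}$ in $B_{2R}^+$, with $C,K>0$ independent of $n$. The extension of $W_n$ by zero satisfies $-\Delta_pW_n\le W_n^{p-1}$ in $B_{2R}$, as one sees by testing with $\min\{W_n/\eps,1\}\psi$, where $0\le\psi\in C^\infty_c(B_{2R})$, and letting $\eps\to0$. Theorem \ref{har}(c) with $s=1/(2K)$ then bounds $W_n$ in $B_R^+$ uniformly in $n$.

By Theorem \ref{reg}, a subsequence converges in $C^1_{loc}(\overline{\Rp})$ to a nonnegative $p$-harmonic function which vanishes on $\partial\Rp$ and equals $1$ at $e_N$. By Theorem \ref{ksz} this function is $y$.
\end{proof}

\begin{proposition}\label{planes}
The solution $u$ is monotone.
\end{proposition}

\begin{proof}
Let
\[
\bar\lambda=\sup\{t\ge0:\ u\le u_\lambda\text{ in }\Sigma_\lambda\text{ whenever }0<\lambda\le t\}\in[0,\infty].
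\]
Then $u_y\ge0$ in $\Sigma_{\bar\lambda}$, and we have to rule out $\bar\lambda<\infty$. In that case $u\le u_{\bar\lambda}$ in $\Sigma_{\bar\lambda}$, and there are $\lambda_n\downarrow\bar\lambda$, with $\lambda_n\le\bar\lambda+1$, such that
\[
S_n:=\{x\in\Sigma_{\lambda_n}:\ u(x)>u_{\lambda_n}(x)\}\ne\emptyset .
\]

\emph{Step 1. We claim that $\bar\lambda>0$ and that}
\begin{equation}\label{claim}
\liminf_{n\to\infty}\,\inf_{S_n}u_{\lambda_n}>0,\qquad \eps_n:=\sup_{S_n}\big(\lambda_n-y+|\nabla u|\big)\longrightarrow0 .
\end{equation}
Take any points $(x_n',y_n)\in S_n$, along any subsequence of indices. By the mean value theorem,
\begin{equation}\label{neg}
u_y(x_n',t_n)<0\qquad\text{for some }t_n\in(y_n,2\lambda_n-y_n).
\end{equation}
In view of Lemma \ref{small}, this forces $u(x_n',1)$ to stay away from zero. Passing to a further subsequence, $y_n\to\bar y\in[0,\bar\lambda]$ and $u(x'+x_n',y)$ converges in $C^1_{loc}(\overline{\Rp})$ to a function $U$. By Theorem \ref{smp}, $U$ is positive, so it solves \eqref{P}.

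If $\bar\lambda=0$, then \eqref{neg} gives $U_y(0,0)\le0$, against \eqref{hopf}. Hence $\bar\lambda>0$. In $\Sigma_{\bar\lambda}$ we have $U_y\ge0$ and $U\le U_{\bar\lambda}$, so Lemma \ref{strict} gives $U<U_{\bar\lambda}$ for $0\le y<\bar\lambda$. Since $U(0,\bar y)\ge U_{\bar\lambda}(0,\bar y)$, it follows that $\bar y=\bar\lambda$. Then $t_n\to\bar\lambda$, and \eqref{neg} shows that $U_y=0$ at $P=(0,\bar\lambda)$. In other words $\nabla U_{\bar\lambda}(P)=\nabla U(P)$. If this vector were not zero, the classical Hopf lemma for $U_{\bar\lambda}-U$ would be violated at $P$. So $\nabla U(P)=0$.

Thus along the last subsequence we have $\lambda_n-y_n\to0$, $\nabla u(x_n',y_n)\to0$ and $u_{\lambda_n}(x_n',y_n)\to U(P)>0$. As the points and the first subsequence were arbitrary, \eqref{claim} follows.

\smallskip
\emph{Step 2. We show that $S_n$ is empty for large $n$.} Write $\lambda=\lambda_n$, and let $w=(u-u_\lambda)^+$ in $\Sigma_\lambda$ and $w=0$ elsewhere. This function is bounded and Lipschitz, and it vanishes unless $\lambda-\eps_n\le y\le\lambda$. For $\sigma\in(0,1]$ set
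\[
\eta=e^{-\sigma|x'|},\qquad\rho=(|\nabla u|+|\nabla u_\lambda|)^{p-2},
\]
\[
I=\int_{S_n}w^{N+1}\eta,\qquad E=\int_{S_n}\rho\,|\nabla w|^2w^{N-1}\eta .
\]
Products of $\rho$ with powers of $|\nabla w|$ are understood to be zero where both gradients vanish. The integrals are finite, and $I>0$ since $S_n\ne\emptyset$. The constants below do not depend on $\sigma$ or on large $n$.

By \eqref{claim}, the values of $u$ and $u_\lambda$ in $S_n$ lie in a fixed compact subset of $(0,\sup_{\Sigma_{\bar\lambda+1}}u]$. Hence $|f(u)-f(u_\lambda)|\le Cw$ in $S_n$. We test the equations for $u$ and $u_\lambda$ with $w^N\eta$, which is allowed by the decay of $\eta$, and subtract. By \eqref{vec},
\begin{equation}\label{cacc}
E\le CI+C\sigma\int_{S_n}\rho\,|\nabla w|\,w^N\eta .
\end{equation}

Suppose that $p>2$, and take $\sigma=1$. Then $\rho\le C$, so the last integral is at most $C(EI)^{1/2}$, and \eqref{cacc} gives $E\le CI$. In $S_n$ we have $f(u)\ge c$ by \eqref{pos}, and $|\nabla u|^{p-1}\le\eps_n^{p/2}\rho^{1/2}$. Testing the equation for $u$ with $w^{N+1}\eta$, we obtain
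\[
cI\le C\int_{S_n}|\nabla u|^{p-1}\big(w^N|\nabla w|+w^{N+1}\big)\eta\le C\eps_n^{p/2}(EI)^{1/2}+C\eps_n^{p-1}I .
\]
Since $E\le CI$ and $I>0$, this is impossible for large $n$.

Suppose that $p\le2$. Then $\rho\ge c$, and the Poincar\'e inequality in the variable $y$, applied to $w^{(N+1)/2}$, gives $I\le C\eps_n^2E$. Fix $n$ so large that $I\le E$ and that the term $CI$ in \eqref{cacc} is at most $E/2$. From $|\nabla w|\le|\nabla u|+|\nabla u_\lambda|$ we get $\rho|\nabla w|\le(\rho|\nabla w|^2)^{(p-1)/p}$. Hence \eqref{cacc} and H\"older's inequality yield
\[
E\le C\sigma E^{\frac{p-1}p}\Big(\int_{S_n}w^{N+p-1}\eta\Big)^{\frac1p}.
\]
With $\tau=(2-p)/(N+1)\ge0$, another use of H\"older's inequality gives
\[
I\le E\le C\sigma^p\int_{S_n}w^{N+p-1}\eta\le C\sigma^pI^{1-\tau}\Big(\int_{\Sigma_\lambda}\eta\Big)^\tau\le C\sigma^{p-(N-1)\tau}I^{1-\tau}.
\]
So $I^\tau\le C\sigma^{p-(N-1)\tau}$, where $(N-1)\tau<1<p$. As $\sigma\downarrow0$ the right-hand side tends to zero, while $I$ is positive and does not decrease. This contradiction proves that $\bar\lambda=\infty$.
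\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition \eqref{pos} holds, so $u$ is monotone by Proposition \ref{planes}. By Theorem \ref{mono} it depends only on $y$, and $u'>0$ by Lemma \ref{strict} and \eqref{hopf}.

We record some facts about an arbitrary monotone solution $u(y)$ under $(h_1)$. It satisfies $((u')^{p-1})'=-f(u)\le0$. If $u$ tends to a finite limit $\ell$, then $u'\to0$ and $f(\ell)=0$, since $(u')^{p-1}$ cannot become negative. If $f>0$ in $(0,\infty)$, it follows that $u\to\infty$; moreover $u'$ is then strictly decreasing, and so positive. Whenever $u'>0$ in $[0,\infty)$, we have
\begin{equation}\label{first}
\frac{p-1}p\,(u')^p+F(u)=M
\end{equation}
for a constant $M$, and this integrates to \eqref{profile}.

Let now $f>0$ in $(0,\infty)$. Since $u\to\infty$, \eqref{first} gives $\int_0^\infty f\le M<\infty$. Conversely, if $\int_0^\infty f\le M<\infty$, then $0<M-F\le M$ in $[0,\infty)$. So \eqref{profile} defines an increasing $C^2$ function on $[0,\infty)$. It vanishes at zero and satisfies \eqref{first}, and hence it solves \eqref{P}.
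\end{proof}

\begin{proof}[Proof of Corollary \ref{bcn}]
If $p<2$, then $(h_2)$ holds: the first alternative when $f(0)=0$, and the second when $f(0)>0$. So Theorem \ref{main} applies. If $p=2$, then $u$ is monotone by the result of \cite{Fa} stated in the Introduction, and Theorem \ref{mono} applies. For bounded $u$, the equality $f(\sup u)=0$ was observed in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
Let $\ell=\sup u$, and choose points at which $u$ tends to $\ell$. They stay away from $\partial\Rp$, because $\nabla u$ is bounded. Translating them to the origin, we obtain in the limit a solution $U\le\ell$ of the equation in a ball, with $U(0)=\ell$. If $f(\ell)<0$, then $-\Delta_p(\ell-U)>0$ near the origin. Theorem \ref{smp} then gives $U\equiv\ell$ there, which is absurd. Hence $u\le t_0$, and we may replace $f$ by $f^+$, which satisfies $(h_1)$ and $(h_2)$.

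If $\sup_{\Sigma_\lambda}u=t_0$ for some $\lambda$, then a limit $U$ of horizontal translates of $u$ takes the value $t_0$ in $\Rp$. Since $-\Delta_p(t_0-U)+C(t_0-U)^{p-1}\ge0$, Theorem \ref{smp} gives $U\equiv t_0$, against the boundary condition. Thus \eqref{pos} holds. By Proposition \ref{planes}, Theorem \ref{mono} and Lemma \ref{strict}, we have $u=u(y)$ and $u'>0$. As seen above, $f(\ell)=0$ and $u'\to0$. Therefore $\ell=t_0$, and $M=F(t_0)$ in \eqref{first}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
A monotone solution depends only on $y$, by Theorem \ref{mono}. It then tends to infinity and satisfies \eqref{first}, which is impossible when $\int_0^\infty f=\infty$. The second statement is contained in Theorem \ref{main}. Finally, $t^q$ satisfies $(h_1)$ and $(h_2)$ for every $q>0$.
\end{proof}

\end{document}
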